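\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{\indent\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\indent\sc Lemma}
\newtheorem{corollary}[theorem]{\indent\sc Corollary}
\newtheorem{proposition}[theorem]{\indent\sc Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{\indent\sc Definition}
\newtheorem{example}[theorem]{\indent\sc Example}
\newtheorem{question}[theorem]{\indent\sc Question}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ii}{\sqrt{-1}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Alb}{Alb}

\begin{document}

\title[Hypersurfaces with non-torsion flat normal bundle]
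{The structure of hypersurfaces with non-torsion flat normal bundle in compact K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a smooth connected hypersurface $Y$ of a compact K\"ahler manifold whose normal bundle is unitary flat and not torsion.
We show that either $Y$ is the preimage of a curve under a fibration onto a surface, or, on a covering of degree at most two, $Y$ is the preimage of a section of a $\mathbb{P}^1$-bundle over a complex torus.
Nothing is assumed on the Ueda type, on semi-positivity, or on the arithmetic of the normal bundle.
In the second case $[Y]$ is semi-positive and $Y$ is a leaf of a global foliation.
Hence Koike's foliation for a semi-positive $[Y]$ extends to the whole manifold unless it comes from a surface.
As an application, we classify such embeddings of complex tori without elliptic quotient, and show that all of them are linearizable.
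\end{abstract}

\maketitle

\section{Introduction}

Throughout, $X$ is a connected compact K\"ahler manifold of dimension $n\geq2$, and $Y\subset X$ is a non-singular connected hypersurface whose normal bundle $N:=[Y]|_Y$ is unitary flat.
The last condition means that $c_1(N)=0$ in $H^2(Y,\R)$, and it implies that $\alpha:=c_1([Y])$ has numerical dimension one.
Koike \cite{K} proved that $[Y]$ is semi-positive exactly when it is unitary flat near $Y$, and that $\alpha$ then determines a holomorphic foliation $\cF_\alpha$ on a domain of $X$.
If $N$ is torsion, $\cF_\alpha$ is a fibration.
If it is not, flatness near $Y$ is a problem with small divisors, and $\cF_\alpha$ need not extend to $X$.
We determine the global structure of $(X,Y)$ for all non-torsion $N$, up to the case of surfaces.
The answer depends on the following number.

\begin{definition}
Let $G$ be a unitary flat line bundle on a connected compact K\"ahler manifold $Z$.
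Consider the smallest complex subtorus of $\Pic^0(Z)$ which contains a positive power of $G$.
Its dual torus is a quotient of $\Alb(Z)$.
We denote by $d(G)$ the dimension of the image of $Z$ in this quotient.
\end{definition}

Thus $d(G)=0$ if and only if $G$ is torsion.
For a line bundle $F$, we denote by $P(F)$ the $\mathbb{P}^1$-bundle obtained by adding a section at infinity $\Sigma_\infty$ to the total space of $F$, and by $\Sigma_0$ its zero section.

\begin{theorem}\label{thm:main1}
Assume that $N$ is not torsion. Then $b_1(X)\leq b_1(Y)$, and $(X,Y)$ is described as follows.
\begin{description}
\item[Case A] $d(N)=1$.
There exist a modification $X'\to X$ which is an isomorphism over a neighborhood of $Y$, a holomorphic surjection $\pi\colon X'\to S$ with connected fibers onto a normal compact surface, and an irreducible $\Q$-Cartier curve $C\subset S$ such that $\pi^*C$ is a positive multiple of $Y$.
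\item[Case B] $d(N)\geq2$ and $b_1(X)=b_1(Y)$.
There exist $F\in\Pic^0(\Alb(X))$, an integer $k>0$, and a holomorphic lift $\Phi\colon X\to P(F)$ of the Albanese map such that $\Phi^*\Sigma_0=kY$.
\item[Case C] $d(N)\geq2$ and $b_1(X)<b_1(Y)$.
There exist a connected compact K\"ahler manifold $X'$ with an involution $\sigma$, and a $\sigma$-invariant holomorphic map $X'\to X$ of degree two which is a trivial covering over a neighborhood of $Y$.
For the two copies $Y^+$ and $Y^-=\sigma(Y^+)$ of $Y$, the pair $(X',Y^+)$ is in Case B, and one can take $\Phi$ with $\Phi^*\Sigma_0=kY^+$ and $\Phi^*\Sigma_\infty=kY^-$.
\end{description}
\end{theorem}

Each case occurs in every dimension $n\geq3$ (see \S\ref{sec:ex}).
The condition $d(N)\geq 2$ concerns only $Y$ and $N$, and does not exclude Liouville-type normal bundles.
It nevertheless settles both the linearization problem and the existence problem for foliations.

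\begin{theorem}\label{thm:main2}
Assume that $d(N)\geq2$.
Then $[Y]$ is unitary flat near $Y$ and semi-positive on $X$.
Moreover, there is a holomorphic foliation of codimension one on $X$ which is non-singular along $Y$ and has $Y$ as a leaf with $\mathrm{U}(1)$-linear holonomy.
It is defined by a closed logarithmic $1$-form on $X$ in Case B, and on $X'$ in Case C.
\end{theorem}

\begin{corollary}\label{cor:main}
If $[Y]$ is semi-positive, then either $\cF_\alpha$ extends to a possibly singular holomorphic foliation on $X$, or $(X,Y)$ comes from a surface as in Case A.
\end{corollary}

When $Y$ is a torus, we determine $X$ itself.

\begin{theorem}\label{thm:main3}
Assume that $Y$ is a complex torus and $d(N)\geq2$.
(If $Y$ has no elliptic quotient, this holds for every non-torsion $N$.)
Then $X$ is bimeromorphic either to $P(N)$ or to the quotient of $P(N)$ by an involution exchanging $\Sigma_0$ and $\Sigma_\infty$.
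The bimeromorphic map identifies a neighborhood of $Y$ in $X$ with a neighborhood of the zero section in $N$.
\end{theorem}

Let us compare these statements with earlier work.
The linearization theorems of Arnol'd \cite{A}, Ueda \cite{U}, and Gong--Stolovitch \cite{GS} need an arithmetic condition on a non-torsion $N$.
Such a condition cannot be dropped for non-compact ambient manifolds, as suspensions of non-linearizable germs show (\cite[\S5.4]{U}, \cite[\S2.2]{CLPT}).
For anticanonical curves in surfaces, Chen--Filip--Sun--Tosatti--Zhang \cite{CFSTZ} recently proved flatness near the curve with no arithmetic condition.
However, the other conclusions of Theorems \ref{thm:main2} and \ref{thm:main3} fail on blow-ups of $\mathbb{P}^2$ at nine points.
There the cubic need not be a leaf of a global foliation (\cite{Sa}, see also \cite{Br}), and its neighborhood need not be linearizable \cite{FT}.
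By Theorem \ref{thm:main1}, such behavior can occur for non-torsion $N$ only on pairs which come from surfaces.

The closest global results are due to Neeman \cite{Ne} and Claudon--Loray--Pereira--Touzet \cite{CLPT}.
In \cite[\S1.2]{CLPT}, a foliation with leaf $Y$ is constructed under the assumptions that $N^k$ extends to a flat bundle on $X$ and that the Ueda type is at least $k$; the general existence problem is left open there.
In Case C no positive power of $N$ extends in this way.
The factorization through a surface in \cite[\S1.4]{CLPT} starts from a given foliation and assumes that $N$ is torsion.
The construction of logarithmic $1$-forms from disjoint divisors goes back to Totaro \cite{T} and Pereira \cite{P}.
We do not classify the pairs $(S,C)$ in Case A, and we do not treat singular $Y$ or hypersurfaces of finite Ueda type with torsion normal bundle.

The proof runs as follows.
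If $d(N)=1$, then $Y$ fibers over a curve, and we move the fibers out of $Y$ by an argument in the spirit of Horikawa's costability theorem \cite{H}.
If $d(N)\geq2$, generic vanishing theory gives a formal closed logarithmic form $\eta$ along $Y$.
We prove its convergence without estimating any power series.
The holomorphic $1$-forms $x$ on $Y$ which are orthogonal to those of $X$ give global logarithmic $2$-forms $\eta\wedge x$.
By comparing these with the rational structure of $H^2(X\setminus Y)$, we find $x_1,x_2$ such that $x_1\wedge x_2$ is non-zero and global as well, provided $b_1(X)<b_1(Y)$.
The three forms $\eta\wedge x_1$, $\eta\wedge x_2$ and $x_1\wedge x_2$ determine $\eta$ up to sign, and this sign is the double covering of Case C.

Section \ref{sec:prelim} contains the cohomological preliminaries.
Sections \ref{sec:d1} and \ref{sec:d2} treat $d(N)=1$ and $d(N)\geq2$.
Theorems \ref{thm:main1} and \ref{thm:main2} and Corollary \ref{cor:main} are proved in \S\ref{sec:proof}, and Theorem \ref{thm:main3} in \S\ref{sec:tori}.
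Examples are given in \S\ref{sec:ex}.

\section{Preliminaries}\label{sec:prelim}

\subsection{On the number $d(G)$}\label{sec:d}

Let $Z$ be a connected compact K\"ahler manifold and $G$ a unitary flat line bundle on $Z$.
Monodromy identifies $\Pic^0(Z)$ with $H^1(Z,\R)/H^1(Z,\mathbb{Z})$, and complex subtori correspond to sub-Hodge structures of $H^1(Z,\Q)$.
Let $M(G)$ correspond to the smallest subtorus containing a positive power of $G$.
Then $d(G)$ is the largest number of forms in $M(G)^{1,0}$ whose wedge product is not zero.
In particular $d(G^m)=d(G)$ for $m\neq0$.

If a positive power of $G$ is the pull-back of a line bundle of degree zero on a compact Riemann surface $R$, then $M(G)$ comes from $H^1(R,\Q)$, so $d(G)\leq1$.
Conversely, if $d(G)=1$, the Stein factorization of the map from $Z$ to the dual torus gives a surjection $f\colon Z\to R$ with connected fibers such that a positive power of $G$ lies in $f^*\Pic^0(R)$.

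We use the following known results.

\begin{theorem}\label{thm:GL}
$(i)$ {\rm(\cite{Be}, \cite{C})} If $H^1(Z,G)\neq0$, then $G$ is torsion or a positive power of $G$ lies in $f^*\Pic^0(R)$ for a holomorphic map $f$ onto a compact Riemann surface $R$. In other words, $d(G)\leq1$.\\
$(ii)$ {\rm(\cite{GL}, \cite{Si}, \cite{W})} For each $m$, the set of $G\in\Pic^0(Z)$ with $h^1(Z,G)\geq m$ is a finite union of translates of subtori by torsion points.
\end{theorem}

Recall also that $G$-valued holomorphic forms on $Z$ are closed, and that $H^0(Z,\Omega^1_Z\otimes G^{-1})$ is conjugate to $H^1(Z,G)$.

\subsection{On fibrations over a Riemann surface}

\begin{lemma}\label{lem:relative}
Let $f\colon Z\to R$ be a holomorphic surjection with connected fibers onto a compact Riemann surface, and set $\cR:=R^1f_*\cO_Z$.
For every non-torsion $G\in\Pic^0(R)$,
\[
H^0(R,\cR\otimes G)=H^0(R,\cR\otimes T_R\otimes G)=0.
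\]
\end{lemma}

\begin{proof}
The genus $g$ of $R$ is positive.
For non-trivial $G\in\Pic^0(R)$, the Leray spectral sequence gives $h^1(Z,f^*G)=g-1+h^0(R,\cR\otimes G)$.
We claim that
\[
E:=\{G\in\Pic^0(R)\mid h^1(Z,f^*G)\geq g\}
\]
is finite.
If $G\in E$ is non-trivial, there is an $f^*G^{-1}$-valued holomorphic $1$-form $\tau$ which is not pulled back from $R$.
Let $R^\circ$ be the set of regular values of $f$.

Suppose that $\tau$ vanishes on all fibers over $R^\circ$.
Then it is the pull-back of a holomorphic form on $R^\circ$, which we write as $u(t)dt$ near a critical value $t=0$.
On a suitable disc in $Z$ we have $t=\zeta^m$, and $u(\zeta^m)\zeta^{m-1}$ is holomorphic at $\zeta=0$.
So $u$ is holomorphic at $0$, contrary to the choice of $\tau$.

Since $\tau$ is closed, its classes on the fibers therefore form a non-zero flat section of $R^1f_*\C\otimes G^{-1}$ on $R^\circ$.
Thus the character of $G$ occurs as a subrepresentation of the monodromy of $R^1f_*\C$.
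As $\pi_1(R^\circ)\to\pi_1(R)$ is surjective, there are finitely many such $G$, which proves the claim.

By Theorem \ref{thm:GL} $(ii)$, $E$ is a finite union of torsion translates of subtori.
Hence it consists of torsion points, and the first vanishing follows.
This vanishing shows that $\cR$ has no torsion.
A non-zero section of $K_R$ then embeds $\cR\otimes T_R$ in $\cR$, which gives the second vanishing.
\end{proof}

\subsection{On the Gysin map}

Fix a K\"ahler form $\omega$ on $X$ and let $i\colon Y\to X$ be the inclusion. Set
\[
K^p:=i^*H^p(X,\Q),\qquad U^p:=\ker\bigl(i_*\colon H^p(Y,\Q)\to H^{p+2}(X,\Q)\bigr).
\]
These are sub-Hodge structures of $H^p(Y,\Q)$.
We write $K^{p,0}$ and $U^{p,0}$ for their spaces of holomorphic $p$-forms.

\begin{lemma}\label{lem:gysin}
$H^{p,0}(Y)=K^{p,0}\oplus U^{p,0}$ for $1\leq p\leq n-1$.
In particular $H^1(Y,\Q)=K^1\oplus U^1$.
\end{lemma}

\begin{proof}
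We show that $U^{p,0}$ is the orthogonal complement of $K^{p,0}$.
Take $\tau\in H^{p,0}(Y)$ and set $\beta:=i_*\tau\in H^{p+1,1}(X)$.
For $\gamma\in H^{p,0}(X)$,
\[
\int_Y\tau\wedge i^*\overline{\gamma}\wedge\omega^{n-1-p}=\int_X\beta\wedge\overline{\gamma}\wedge\omega^{n-1-p}.
\]
So $\tau$ is orthogonal to $K^{p,0}$ if and only if $\beta\wedge\omega^{n-1-p}=0$ in cohomology.
It remains to see that this forces $\beta=0$.
This is clear if $p=n-1$.
Otherwise $\beta$ is primitive, and
\[
\int_X\beta\wedge\overline{\beta}\wedge\omega^{n-2-p}=\int_Y\tau\wedge\overline{\tau}\wedge c_1(N)\wedge\omega^{n-2-p}=0.
\]
Hence $\beta=0$ by the Hodge--Riemann relations.
\end{proof}

If $i^*$ is not injective on $H^1(X,\Q)$, then a multiple of $Y$ is a fiber of a fibration \cite[Proposition 2.7]{CLPT}, so $N$ is torsion.
For non-torsion $N$ we therefore have
\begin{equation}\label{eq:betti}
b_1(Y)=b_1(X)+\dim U^1.
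\end{equation}

\section{Deformation of fibers when $d(N)=1$}\label{sec:d1}

In this section we assume $d(N)=1$ and prove the assertion of Case A.
If $n=2$ one takes $S=X$, so let $n\geq3$.
By \S\ref{sec:d}, there are a surjection $f_0\colon Y\to R_0$ with connected fibers and $k>0$ with $N^k\in f_0^*\Pic^0(R_0)$.
Since $\Pic^0(R_0)$ is divisible, there is $G_0\in\Pic^0(R_0)$ such that $N\otimes f_0^*G_0^{-1}$ is torsion.
Note that $G_0$ is not torsion.

\subsection{A neighborhood of a smooth fiber}

\begin{proposition}\label{prop:local}
Every smooth fiber $D_0$ of $f_0$ has a neighborhood $W_0$ in $X$ with a proper holomorphic surjection $g\colon W_0\to\Delta_0$ onto a connected normal Stein surface, such that all fibers of $g$ are irreducible of dimension $n-2$ and $Y\cap W_0$ is a union of fibers.
\end{proposition}

\begin{proof}
The torsion bundle $N\otimes f_0^*G_0^{-1}$ defines a connected cyclic \'etale covering $\widetilde Y\to Y$.
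It extends to a covering $\widetilde V\to V$ of a tubular neighborhood of $Y$.
Let $f\colon\widetilde Y\to R$ be given by the Stein factorization of $\widetilde Y\to R_0$.
The normal bundle of $\widetilde Y$ is $f^*G$, where the pull-back $G\in\Pic^0(R)$ of $G_0$ is not torsion.

Let $\cI$ be the ideal sheaf of $\widetilde Y$.
Regard $\cO_{\widetilde V}/\cI^{m+1}$ as a sheaf on the topological space $\widetilde Y$, and set $\cA_m:=f_*(\cO_{\widetilde V}/\cI^{m+1})$.
Then $\cA_0=\cO_R$, and with $\cR:=R^1f_*\cO_{\widetilde Y}$ we have exact sequences
\[
0\to G^{-m}\to\cA_m\to\cA_{m-1}\xrightarrow{\ \delta_m\ }\cR\otimes G^{-m}\qquad(m\geq1).
\]
The \v{C}ech description of $\delta_m$ shows that it is a $\C$-linear derivation, where $\cA_{m-1}$ acts on the target through $\cO_R$.

We show $\delta_m=0$ by induction on $m$.
Assume that $\delta_l=0$ for $l<m$.
Then $\cA_{m-1}\to\cO_R$ is surjective; let $\mathcal{J}$ be its kernel.
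If $m=1$, then $\mathcal{J}=0$.
If $m\geq2$, a local generator of $G^{-1}\subset\cA_1$ lifts to a section $w$ of $\mathcal{J}$, and $w^l$ generates the graded piece $G^{-l}$ of $\cA_{m-1}$ for $l<m$.
Thus $\mathcal{J}=w\cA_{m-1}$ locally, and $\mathcal{J}/\mathcal{J}^2=G^{-1}$.
By the Leibniz rule, $\delta_m|_{\mathcal{J}}$ factors through an $\cO_R$-linear map $G^{-1}\to\cR\otimes G^{-m}$.
This map is zero by Lemma \ref{lem:relative}, since $G^{1-m}$ is not torsion.
In either case $\delta_m$ descends to a derivation from $\cO_R$ to the coherent sheaf $\cR\otimes G^{-m}$.
Such a derivation is a section of $\cR\otimes T_R\otimes G^{-m}$, and is zero by the same lemma.

Let $D=f^{-1}(c)$ be a component of the preimage of $D_0$; it is a smooth fiber of $f$.
Since all $\delta_m$ vanish, a coordinate of $R$ centered at $c$ and a generator of $G^{-1}_c$ lift to elements $z$ and $w$ of $\varprojlim\cA_{m,c}$.
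They define functions on every infinitesimal neighborhood of $D$ in $\widetilde V$, and these functions generate the ideal of $D$.
So $N_{D/\widetilde V}=\cO_D^{\oplus2}$.
Moreover, the fibers of $(z,w)$ form a formal two-parameter deformation of $D$ whose Kodaira--Spencer map to $H^0(D,N_{D/\widetilde V})$ is bijective.
Hence the Douady space of $\widetilde V$ is smooth of dimension two at $D$.

The map from the universal family to $\widetilde V$ is injective on $D$ and locally biholomorphic along $D$.
It therefore identifies the family over a small ball $\Delta$ with a neighborhood $W$ of $D$.
Let $\Gamma$ be the stabilizer of $D$ in the covering group.
We may take $\Delta$ to be $\Gamma$-invariant and so small that $W_0:=W/\Gamma$ is an open subset of $V$.
Let $g\colon W_0\to\Delta_0:=\Delta/\Gamma$ be the induced map.
As $\Delta_0$ is Stein, every connected compact analytic subset of $W_0$ lies in a fiber of $g$.
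In particular the fibers of $f_0$ close to $D_0$ are fibers of $g$, and the last assertion follows by shrinking $\Delta$.
\end{proof}

\subsection{The family of cycles}

The general fibers of $g$ are disjoint from $Y$ and have a common volume $v$.
A cycle close to one of them lies in $W_0$, so it is a sum of fibers, and by continuity of the volume it is a single fiber.
Thus the general fibers of $g$ fill an open subset of a two-dimensional irreducible component of the Barlet space of $X$.
This component is compact because $X$ is K\"ahler (\cite{Fu}, \cite{L}).
Let $S$ be its normalization and $(Z_s)_{s\in S}$ the family of cycles.
Let $\mathcal{X}\subset S\times X$ be its graph, with projections $q\colon\mathcal{X}\to S$ and $p\colon\mathcal{X}\to X$.
Since the general cycle is irreducible, $\mathcal{X}$ is irreducible of dimension $n$ and every $Z_s$ has connected support.
The map $p$ is surjective, and every $Z_s$ has volume $v$.

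\begin{lemma}\label{lem:limit}
If $Z_s$ meets $Y$, then its support lies in a fiber of $f_0$.
\end{lemma}

\begin{proof}
Take a holomorphic disc in $S$ centered at $s$ whose other points correspond to irreducible cycles disjoint from $Y$.
Pull the family back to the disc and resolve it by blow-ups.
We obtain a manifold $\mathcal{Z}$ over the disc and a map $\phi\colon\mathcal{Z}\to X$.
The central fiber $\sum b_jE_j$ is connected, it maps onto the support of $Z_s$, and we may assume that each $E_j$ is a compact K\"ahler manifold.
We have $\phi^*Y=\sum a_jE_j\neq0$.

Set $\lambda:=\max a_j/b_j>0$ and $E:=\sum(\lambda b_j-a_j)E_j\geq0$.
If $a_j=\lambda b_j$, then $\phi(E_j)\subset Y$.
So $E|_{E_j}$ is an effective $\Q$-divisor with zero Chern class, and hence is zero.
Thus $a_l=\lambda b_l$ for every $E_l$ meeting $E_j$, and $E=0$ by connectedness.
It follows that every $E_j$ is mapped into $Y$ and that $\phi^*N|_{E_j}$ is torsion.
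Then the pull-back of $G_0$ to $E_j$ is also torsion.
If $f_0\circ\phi\colon E_j\to R_0$ were surjective, $\Pic^0(R_0)\to\Pic^0(E_j)$ would have finite kernel, and $G_0$ would be torsion.
So each $\phi(E_j)$ lies in a fiber of $f_0$, and by connectedness they all lie in the same one.
\end{proof}

\begin{proposition}\label{prop:A}
If $d(N)=1$, the assertion of Case A holds.
\end{proposition}

\begin{proof}
A fiber of $f_0$ supports only finitely many $(n-2)$-cycles of volume $v$.
By Lemma \ref{lem:limit}, $p$ has finite fibers over $Y$, so it is finite over a neighborhood of $Y$.

Take $x\in D_0$. Every $Z_s$ through $x$ has support $D_0$.
As $S$ is compact, every $Z_s$ through a point $x'$ close to $x$ is contained in $W_0$.
Its support is then the fiber of $g$ through $x'$, and for general $x'$ its multiplicity is one because its volume is $v$.
So $p$ has degree one.
By Zariski's main theorem, $p$ is an isomorphism over a neighborhood of $Y$.

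Let $X'$ be a resolution of $\mathcal{X}$ which does not change its smooth locus, let $\pi\colon X'\to S$ be induced by $q$, and set $C:=\pi(Y)$.
Lemma \ref{lem:limit} gives $\pi^{-1}(C)=Y$.
The fibers of $\pi$ over $C$ have dimension $n-2$, so $C$ is an irreducible curve.
It is locally irreducible, since $Y$ is smooth and the fibers are connected.
For $x\in Y$, choose a germ of smooth surface $(T,x)$ meeting $\pi^{-1}(\pi(x))$ only at $x$.
Then $(T,x)\to(S,\pi(x))$ is finite and surjective.
The norm of the restriction to $T$ of a local equation of $Y$ is a holomorphic function whose zero set is $C$.
Thus $C$ is $\Q$-Cartier, and $\pi^*C$ is a positive multiple of $Y$.
\end{proof}

\section{Logarithmic forms when $d(N)\geq2$}\label{sec:d2}

In this section we assume $d(N)\geq2$, so that $n\geq3$. We set $M:=M(N)$.
By Theorem \ref{thm:GL} $(i)$,
\begin{equation}\label{eq:vanish}
H^1(Y,N^m)=0\quad\text{and}\quad H^0(Y,\Omega^1_Y\otimes N^m)=0\qquad\text{for all }m\neq0.
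\end{equation}
Let $\cI$ now be the ideal sheaf of $Y$ in $X$, and let $\cE:=\Omega^1_X(\log Y)$.
On a fine covering of $Y$ by coordinate balls, choose defining functions $w_j$ of $Y$ such that $t_{jl}:=(w_j/w_l)|_Y$ is locally constant of modulus one.

\subsection{Boundary values of logarithmic forms}

A section $\Theta$ of $\bigwedge^p\cE$ can be written locally as $(dw_j/w_j)\wedge a_j+b_j$ with $a_j$, $b_j$ holomorphic.
Since $d\log(w_j/w_l)$ pulls back to zero on $Y$, the forms $i^*a_j$ and $i^*b_j$ glue to holomorphic forms $a$ and $b$ on $Y$.
We call $(a,b)$ the {\it boundary value} of $\Theta$; here $a$ is the residue.
The boundary value is zero if and only if $\Theta$ is a section of $\cI\cdot\bigwedge^p\cE$.

Let $H\to Y$ be the unit circle bundle of $N$.
If $v_j$ is the flat fiber coordinate given by $dw_j$, then $e:=(2\pi)^{-1}d\arg v_j$ is a closed real form on $H$, and
\[
H^1(H,\R)=H^1(Y,\R)\oplus\R e.
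\]
We omit pull-backs from $Y$ to $H$ in the notation.
Identify a neighborhood of $Y$ smoothly with a neighborhood of the zero section of $N$, and embed $H$ in $X\setminus Y$ by $v\mapsto\varepsilon v$.
As $\varepsilon\to0$, the pull-back of $\Theta$ converges uniformly to $2\pi\ii\,e\wedge a+b$.
So for closed $\Theta$,
\begin{equation}\label{eq:boundary}
\{\Theta\}|_H=\{2\pi\ii\,e\wedge a+b\}\quad\text{in }H^p(H,\C).
\end{equation}

Global logarithmic forms on $X$ are closed (\cite{De}, \cite{No}).
Every element of $U^{p,0}$ is the residue of a global section of $\bigwedge^{p+1}\cE$, because the connecting map $H^0(Y,\Omega^p_Y)\to H^1(X,\Omega^{p+1}_X)$ of the residue sequence is a multiple of $i_*$.

\begin{lemma}\label{lem:Omega}
For every $y\in U^{1,0}$, there is $\Omega_y\in H^0(X,\bigwedge^2\cE)$ with boundary value $(y,0)$.
\end{lemma}

\begin{proof}
Take a global logarithmic $2$-form $\Omega$ with boundary value $(y,b)$.
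By Lemma \ref{lem:gysin}, we may subtract a holomorphic $2$-form on $X$ and assume that $b\in U^{2,0}$.
Then there is a global logarithmic $3$-form $\Theta$ with boundary value $(b,c)$ for some $c\in H^{3,0}(Y)$.
The form $\Omega\wedge\overline{\Theta}\wedge\omega^{n-3}$ is closed on $X\setminus Y$, and $H$ bounds a compact domain there.
Stokes' theorem and (\ref{eq:boundary}) give
\[
\int_Y(y\wedge\overline{c}-b\wedge\overline{b})\wedge\omega^{n-3}=0.
\]
The form $y\wedge\overline{c}\wedge\omega^{n-3}$ has type $(n-2,n)$, so it vanishes on $Y$. Hence $b=0$.
\end{proof}

\subsection{Comparison with the rational structure}

Lemma \ref{lem:Omega} is a relation involving the real class $e$.
The difference between $e$ and a rational class is the monodromy of $N$, and this has the following consequence.

\begin{lemma}\label{lem:rational}
$M\wedge U^1\subset K^2$.
\end{lemma}

\begin{proof}
Let $I$ be the image of $H^2(X\setminus Y,\Q)\to H^2(H,\Q)$, and set
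\[
L:=\{x\in H^1(H,\Q)\mid x\wedge U^1\subset I\},\qquad L_0:=L\cap H^1(Y,\Q).
\]
By the Mayer--Vietoris sequence, a class in $H^2(Y,\Q)$ pulls back to an element of $I$ if and only if it lies in $K^2$.
So $L_0$ is the kernel of $H^1(Y,\Q)\to\mathrm{Hom}(U^1,H^2(Y,\Q)/K^2)$, and is a sub-Hodge structure.

By Lemma \ref{lem:Omega} and (\ref{eq:boundary}), $e\wedge y\in I\otimes\C$ for $y\in U^{1,0}$.
Since $e$ is real, the same holds for $\overline{y}$.
Thus $e\in L\otimes\R$.
In particular, $L$ contains a class $e_0$ whose integral on the fibers of $H\to Y$ is one, and $\nu:=e-e_0$ lies in $L_0\otimes\R$.

Take $k>0$ such that $ke_0$ is integral.
Let $\gamma$ be a loop in $Y$ and $\rho(\gamma)\in\mathrm{U}(1)$ the monodromy of $N$ along it.
Lift $\gamma$ horizontally to $H$ and close the lift up along a fiber, obtaining a loop $\widetilde\gamma$. Then
\[
\rho(\gamma)^{k}=\exp\Bigl(-2\pi\ii\,k\int_{\widetilde\gamma}e\Bigr)=\exp\Bigl(-2\pi\ii\,k\int_\gamma\nu\Bigr).
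\]
So $N^k$ lies in the subtorus of $\Pic^0(Y)$ defined by $L_0$, and $M\subset L_0$ by the minimality of $M$.
\end{proof}

\begin{proposition}\label{prop:two}
Assume that $U^1\neq0$. \\
$(i)$ No positive power of $N$ is the restriction of an element of $\Pic^0(X)$.\\
$(ii)$ There exist $x_1,x_2\in U^{1,0}$ such that $0\neq x_1\wedge x_2\in K^{2,0}$.
\end{proposition}

\begin{proof}
Lemma \ref{lem:rational}, the projection formula, and Lemma \ref{lem:gysin} give
\begin{equation}\label{eq:three}
M^{1,0}\wedge U^{1,0}\subset K^{2,0},\quad K^{1,0}\wedge U^{1,0}\subset U^{2,0},\quad K^{2,0}\cap U^{2,0}=0.
\end{equation}

$(i)$ Otherwise $M\subset K^1$.
Take a non-zero $y\in U^{1,0}$.
By (\ref{eq:three}), $x\wedge y=0$ for all $x\in M^{1,0}$, which contradicts $d(N)\geq2$.

$(ii)$ Write $x\in M^{1,0}$ as $x'+x''$ with $x'\in K^{1,0}$ and $x''\in U^{1,0}$.
Since $x'\wedge x''=x\wedge x''$, it follows from (\ref{eq:three}) that
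\begin{equation}\label{eq:prop}
x'\wedge x''=0\qquad\text{for all }x\in M^{1,0}.
\end{equation}
We have seen that $M\not\subset K^1$, so the forms $x$ with $x''\neq0$ span $M^{1,0}$.
By (\ref{eq:prop}), each of them is proportional to $x''$ at a general point.
If all the $x''$ were pointwise proportional, we would get $d(N)\leq1$.
Hence there are $x_1,x_2\in M^{1,0}$ with $x_1''\wedge x_2''\neq0$.

On the connected open set where this $2$-form does not vanish, $x_j'=\lambda_jx_j''$ with holomorphic functions $\lambda_j$.
Applying (\ref{eq:prop}) to $x_1+x_2$ gives $\lambda_1=\lambda_2=:\lambda$.
All the forms are closed, so $d\lambda\wedge x_1''=d\lambda\wedge x_2''=0$, and $\lambda$ is constant.
Then $x_j'\in K^{1,0}\cap U^{1,0}=0$.
Thus $x_1,x_2\in M^{1,0}\cap U^{1,0}$, and $x_1\wedge x_2\in K^{2,0}$ by (\ref{eq:three}).
\end{proof}

\subsection{Formal closed forms}

A {\it formal} section of a vector bundle on $X$ means a section of its $\cI$-adic completion along $Y$.
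A holomorphic section on $X$ whose completion is zero vanishes identically.

By (\ref{eq:vanish}), every \v{C}ech $1$-cocycle of formal functions vanishing on $Y$ is a coboundary of such functions: one removes its terms in $\cI^m/\cI^{m+1}=N^{-m}$ successively.
Applying this to $\log(w_j/(t_{jl}w_l))$, we obtain formal defining functions $\widehat w_j$ with $\widehat w_j/w_j=1$ on $Y$ and $\widehat w_j=t_{jl}\widehat w_l$. Then
\[
\eta:=d\widehat w_j/\widehat w_j
\]
is a closed formal section of $\cE$ with boundary value $(1,0)$.
Next let $x\in H^{1,0}(Y)$, and extend local primitives of $x$ to holomorphic functions $z_j$ on the balls.
The cocycle $z_j-z_l$ is the sum of a locally constant cocycle and a cocycle vanishing on $Y$.
Removing the latter, we obtain a closed formal $1$-form $\widehat x$ without pole such that $i^*\widehat x=x$.

\begin{lemma}\label{lem:unique}
A closed formal section $\Theta$ of $\bigwedge^2\cE$ with zero boundary value is zero.
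\end{lemma}

\begin{proof}
Suppose that $\Theta$ is divisible by $\cI^m$, which is the case for $m=1$.
Modulo $\cI^{m+1}$ it equals $\widehat w_j^{\,m}(\eta\wedge a+b)$, where $a$ and $b$ are $N^{-m}$-valued holomorphic forms on $Y$ of degrees one and two.
By (\ref{eq:vanish}), $a=0$.
The ideal $\cI^{m+1}$ defines a subcomplex of the logarithmic de Rham complex, so $0=d\Theta\equiv\widehat w_j^{\,m}(m\,\eta\wedge b+db)$ modulo $\cI^{m+1}$.
Hence $b=0$, and the lemma follows by induction on $m$.
\end{proof}

\subsection{Extension of $\eta$ up to sign}

\begin{theorem}\label{thm:square}
Assume that $U^1\neq0$.
Then $\eta\otimes\eta$ is the completion of a meromorphic section $Q$ of $\cE\otimes\cE$ on $X$ which is holomorphic near $Y$.
The form $\eta$ converges near $Y$.
\end{theorem}

\begin{proof}
Take $x_1,x_2$ as in Proposition \ref{prop:two}.
Let $\Omega_j:=\Omega_{x_j}$ for $j=1,2$, and let $\Omega_3$ be a holomorphic $2$-form on $X$ with $i^*\Omega_3=x_1\wedge x_2$.
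By Lemma \ref{lem:unique}, their completions are
\[
\Omega_1=\eta\wedge\widehat x_1,\qquad\Omega_2=\eta\wedge\widehat x_2,\qquad\Omega_3=\widehat x_1\wedge\widehat x_2.
\]
The formal form $\Psi:=\eta\wedge\widehat x_1\wedge\widehat x_2$ is not zero, since its residue is $x_1\wedge x_2$.

Define $T\in H^0(X,\cE\otimes\bigwedge^3\cE)$ by $T(\xi):=-(\iota_\xi\Omega_1)\wedge\Omega_2$ for $\xi\in\cE^*$. Formally,
\[
T(\xi)=-\bigl(\eta(\xi)\widehat x_1-\widehat x_1(\xi)\eta\bigr)\wedge\eta\wedge\widehat x_2=\eta(\xi)\Psi,
\]
so $T=\eta\otimes\Psi$.
Taking the wedge product of the first factor with $\Omega_3$, we obtain a non-zero global section $T'$ of $\mathcal{B}:=(\bigwedge^3\cE)^{\otimes2}$ whose completion is $\Psi\otimes\Psi$.

Regard $T\otimes T$ as a section of $\cE^{\otimes2}\otimes\mathcal{B}$.
Its completion is $\eta\otimes\eta\otimes T'$.
So the global section $(T\otimes T)\wedge T'$ of $\cE^{\otimes2}\otimes\bigwedge^2\mathcal{B}$ has zero completion, and vanishes on $X$.
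This means that $T\otimes T=Q\otimes T'$ for a meromorphic section $Q$ of $\cE^{\otimes2}$ on $X$.
At a point of $Y$, each coefficient of $Q$ is a quotient of holomorphic germs whose denominator divides the numerator in the $\cI$-adic completion of the local ring.
By faithful flatness, $Q$ is holomorphic there, and its completion is $\eta\otimes\eta$.

It follows that $Q$ is symmetric and of rank at most one on all of $X$.
Its coefficient of $(dw_j/w_j)^{\otimes2}$ equals one on $Y$.
So near $Y$ it is the square of a unique holomorphic section of $\cE$ with residue one, and the completion of this section is $\eta$.
\end{proof}

\section{Proof of main theorems}\label{sec:proof}

\subsection{Proof of Theorem \ref{thm:main1}}

The inequality $b_1(X)\leq b_1(Y)$ is (\ref{eq:betti}), and Case A is Proposition \ref{prop:A}.
In the other two cases we use the following construction.
Suppose that $Y'$ is an effective divisor disjoint from $Y$ and that $[kY-Y']\in\Pic^0(X)$.
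This bundle is the pull-back of some $F\in\Pic^0(\Alb(X))$.
Its meromorphic section $t$ with divisor $kY-Y'$ has no point of indeterminacy.
So $t$ defines a holomorphic lift $\Phi\colon X\to P(F)$ of the Albanese map, with $\Phi^*\Sigma_0=kY$ and $\Phi^*\Sigma_\infty=Y'$.

\smallskip
{\it Case B.}
By (\ref{eq:betti}), $U^1=0$, so $\Pic^0(X)\to\Pic^0(Y)$ is surjective.
Take $k>0$ and $G\in\Pic^0(X)$ with $G|_Y=N^k$.
If $d(G)\leq1$, then a positive power of $G$, and hence of $N$, would be trivial or pulled back from a bundle of degree zero on a curve.
So $d(G)\geq2$, and $H^1(X,G^{-1})=0$ by Theorem \ref{thm:GL} $(i)$.

Set $E:=[kY]\otimes G^{-1}$. Then $E|_Y$ is trivial and $E(-kY)=G^{-1}$.
From (\ref{eq:vanish}) and the exact sequences
\[
0\to E(-(m+1)Y)\to E(-mY)\to N^{-m}\to0\qquad(1\leq m\leq k-1),
\]
we obtain $H^1(X,E(-Y))=0$ by descending induction.
Hence a nowhere vanishing section of $E|_Y$ extends to $X$.
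Its zero divisor $Y'$ is disjoint from $Y$ and satisfies $[kY-Y']=G$, so the construction above applies.

\smallskip
{\it Case C.}
By (\ref{eq:betti}), $U^1\neq0$. Let $Q$ be as in Theorem \ref{thm:square}.
Outside a proper analytic subset of $X$, the covectors $a$ with $a\otimes a=Q$ form an \'etale double covering.
By the Grauert--Remmert theorem, it extends to a finite covering $\overline{X}\to X$ with $\overline{X}$ normal, and $a\mapsto-a$ extends to an involution $\sigma$.
Near $Y$ this covering is trivial, with sheets $a=\pm\eta$.

We claim that $\overline{X}$ is connected.
Otherwise $\eta$ extends to a meromorphic form on $X$, which is closed by the identity theorem.
Its polar components $Z_l$ other than $Y$ are disjoint from $Y$.
Its residue along $Y$ is one, so by the residue theorem the class of $Y$ in $H^2(X,\C)$ is a linear combination of the classes of the $Z_l$.
These classes are rational, so the coefficients can be taken rational.
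Then $[kY+\sum n_lZ_l]\in\Pic^0(X)$ for some integers $k>0$ and $n_l$.
This bundle restricts to $N^k$ on $Y$, contrary to Proposition \ref{prop:two} $(i)$.

Let $X'\to\overline{X}$ be a $\sigma$-equivariant projective resolution which is an isomorphism over the smooth locus.
Since $\overline{X}$ is finite over $X$, the manifold $X'$ is K\"ahler.
Take a $\sigma$-invariant K\"ahler form $\omega'$, and let $\beta$ be the real class of $Y^+-Y^-$.
Then $\beta\cdot\{\omega'\}^{n-1}=0$ because $\sigma^*\beta=-\beta$.
Also $\beta^2=0$, because $Y^+$ and $Y^-$ are disjoint and have flat normal bundles.
By the Hodge index theorem $\beta=0$, so $[kY^+-kY^-]\in\Pic^0(X')$ for some $k>0$.
The construction above gives $\Phi$.
Finally, this bundle extends $N^k$ from $Y^+$, so $b_1(X')=b_1(Y^+)$ by Proposition \ref{prop:two} $(i)$ and (\ref{eq:betti}). \qed

\subsection{Proof of Theorem \ref{thm:main2}}\label{sec:proof2}

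In Case B, write the section $t$ in local flat unitary frames.
Then $d\log t$ is a closed logarithmic form on $X$.
Near $Y$, local $k$-th roots of $t$ are defining functions $w_j$ of $Y$ whose ratios are locally constant of modulus one.
So $[Y]$ is unitary flat near $Y$.
The foliation defined by $d\log t$ is given there by $dw_j=0$, and has the required properties.

In Case C, apply this to $(X',Y^+)$.
The function $\log|t|+\sigma^*\log|t|$ extends pluriharmonically to the compact manifold $X'$, so it is constant.
Thus $\sigma^*d\log t=-d\log t$.
The foliation descends to $X'/\sigma$, and hence to $X$.
The assertions near $Y$ follow because the covering is trivial there.

In both cases $h:=-\log|w_j|^2$ is a pluriharmonic function on a punctured neighborhood of $Y$.
Take a large $r$ and a smooth convex function $\chi$ which is constant on $(-\infty,r]$ and is the identity on $[r+1,\infty)$. Then
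\[
\theta:=\frac{\ii}{2\pi}\,\chi''(h)\,\partial h\wedge\overline{\partial}h,
\]
extended by zero, is semi-positive.
It is the Chern form of the smooth metric on $[Y]$ for which the canonical section has squared norm $e^{-\chi(h)}$. \qed

\subsection{Proof of Corollary \ref{cor:main}}

If $N$ is torsion, then $\cF_\alpha$ is defined by a fibration of $X$ \cite[\S6]{K}.
If $d(N)=1$, we are in Case A.
Suppose that $d(N)\geq2$.
By \cite[\S1 and \S6]{K}, $\cF_\alpha$ is defined on a connected open set containing a punctured neighborhood of $Y$, and every smooth semi-positive representative of $\alpha$ vanishes on its leaves.
Apply this to the form $\theta$ of \S\ref{sec:proof2}.
On the open set $\{\theta\neq0\}$, the foliation $\cF_\alpha$ agrees with that of Theorem \ref{thm:main2}.
By the identity theorem they agree on the whole domain of $\cF_\alpha$. \qed

\section{Complex tori and the linearization problem}\label{sec:tori}

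If $Y$ is a torus and $d(N)=1$, then the dual torus in the definition of $d(N)$ is an elliptic quotient of $Y$.
This proves the remark in parentheses in Theorem \ref{thm:main3}.

\begin{proof}[Proof of Theorem \ref{thm:main3}]
First assume that $(X,Y)$ is in Case B. Set $A:=\Alb(X)$, and let $F$, $t$ and $\Phi$ be as in \S\ref{sec:proof}.
Since $i^*$ is bijective on $H^1(X,\Q)$, the Albanese map restricts to a finite \'etale map $a\colon Y\to A$, and $a^*F=N^k$. Define
\[
\psi\colon P(N)\to P(F),\qquad(y,v)\mapsto(a(y),v^{\otimes k}).
\]
This is a finite map which is \'etale over $F^\times:=P(F)\setminus(\Sigma_0\cup\Sigma_\infty)$.

On a tubular neighborhood $V$ of $Y$, the Albanese map lifts through $a$ to a holomorphic retraction $r\colon V\to Y$.
Then $t|_V$ is a section of $r^*N^k$ with divisor $kY$.
Its local $k$-th roots define a section $w$ of $r^*N\otimes G$ with divisor $Y$, where $G$ is a flat bundle of finite order.
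Restricting to $Y$ gives $N\otimes G|_Y\cong N$, so $G$ is trivial.
The map $(r,w)\colon V\to N$ is the identity on $Y$ and is locally biholomorphic along $Y$.
After shrinking $V$ it is an open embedding, and $\Phi|_V=\psi\circ(r,w)$.
Since $\Phi^{-1}(\Sigma_0)=Y$, the maps $\Phi$ and $\psi$ are therefore isomorphic over a small disc bundle $B$ around $\Sigma_0$.
In particular $\Phi$ is surjective and generically finite.

Let $X\to X_1\to P(F)$ be the Stein factorization of $\Phi$.
The branch locus of the finite map $X_1\to P(F)$ has pure codimension one, and its components other than $\Sigma_0$ do not meet $\Sigma_0$.
Such a component is a compact hypersurface in the total space $P(F)\setminus\Sigma_0$ of $F^{-1}$.
It is defined by a monic polynomial whose other coefficients lie in the spaces $H^0(A,F^{-l})$ with $l>0$.
These spaces are zero because $F$ is not torsion, so the component is $\Sigma_\infty$.

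Thus $X_1$ and $P(N)$ are normal finite coverings of $P(F)$ which are \'etale over $F^\times$ and isomorphic over $B\setminus\Sigma_0$.
The inclusion of $B\setminus\Sigma_0$ in $F^\times$ is a homotopy equivalence, so the two coverings are isomorphic.
We obtain a bimeromorphic morphism $X\to P(N)$ which equals $(r,w)$ near $Y$.

In Case C, apply this to $(X',Y^+)$.
The involution $\sigma$ acts on $\Alb(X')$, and it sends $F$ to $F^{-1}$ and $t$ to $t^{-1}$.
So it induces an automorphism of $P(F)$ which exchanges the two sections and makes $\Phi$ equivariant.
Hence $\sigma$ acts on the Stein factorization $P(N)$ and exchanges its two sections.
The manifold $X$ is bimeromorphic to $X'/\sigma$, and so to $P(N)/\sigma$, by maps which are biholomorphic near $Y$.
\end{proof}

\section{Examples}\label{sec:ex}

\subsection{The blow-up of $\mathbb{P}^2$ at nine points}

\begin{example}
Let $S$ be the blow-up of $\mathbb{P}^2$ at nine very general points of a smooth cubic, and $C$ the strict transform of the cubic.
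For a connected compact K\"ahler manifold $Z$, the pair $(S\times Z,C\times Z)$ is in Case A.
The bundle $[C\times Z]$ is semi-positive by \cite{CFSTZ}.
The foliation $\cF_\alpha$ does not extend, because its restriction to a general slice $S\times\{z\}$ would have $C$ as a leaf, contrary to \cite{Sa}.
So the second alternative of Corollary \ref{cor:main} is needed in every dimension.
\end{example}

\subsection{Ruled manifolds and their quotients}

\begin{example}
For any connected compact K\"ahler manifold $Y$ and any unitary flat $N$ with $d(N)\geq2$, the pair $(P(N),\Sigma_0)$ is in Case B.
\end{example}

\begin{example}
Let $Y=\C^g/\Lambda$ be a simple torus with $g\geq2$, and let $N$ be given by a character $\rho\colon\Lambda\to\mathrm{U}(1)$ of infinite order.
Then $P(N)$ is the quotient of $\C^g\times\mathbb{P}^1$ by $(z,v)\sim(z+\lambda,\rho(\lambda)v)$.
The involution $(z,v)\mapsto(-z,1/v)$ exchanges $\Sigma_0$ and $\Sigma_\infty$ and has only isolated fixed points.
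Blowing these up and taking the quotient, we obtain a compact K\"ahler manifold $X$ which contains $Y$ with normal bundle $N$.
The involution acts by $-1$ on $H^1(P(N),\Q)$, so $b_1(X)=0$ and $(X,Y)$ is in Case C.
Here $Q=(dv/v)^{\otimes2}$ is defined on $X$, while $dv/v$ is not.
\end{example}

Koike's foliation also exists for semi-positive classes which contain no divisor, such as those on the K3 surfaces in \cite[\S7.3]{K}.
Our arguments use the compact leaf $Y$ and do not apply to them.

\begin{question}
Let $\alpha$ be a class of numerical dimension one with more than one smooth semi-positive representative.
If $\cF_\alpha$ does not extend to $X$, is it pulled back from a surface?
\end{question}

\end{document}
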